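\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\bb}{\mathbf b}
\newcommand{\bV}{\mathbf V}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title{The Jones--Wolff theorem for degenerate elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be any bounded domain in the plane, and let $\delta$ be the distance to its
boundary. We prove that for $0<\beta\le1$ the elliptic measure of
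$-\dv\delta^{-\beta}\nabla$ is carried by a set of $\sigma$-finite length. For $\beta=0$
this is the theorem of Jones and Wolff, in the sharp form due to Wolff. The sign of $\beta$
is decisive: for every $\beta\in(-1,0)$ the dimension of the elliptic measure can be
arbitrarily close to $2$. For small negative $\beta$ we prove instead the lower bound of
Makarov's theorem. On the von Koch snowflake, the dimension goes from above $1$ to below $1$
as $\beta$ increases through $0$. We also show, for $0<\beta<1$ and 1-sided NTA domains with
Ahlfors regular boundaries, that the $A_\infty$ property of the elliptic measure implies
uniform rectifiability.
\end{abstract}

\maketitle

\noindent{\bf Key words:} degenerate elliptic operators, elliptic measure, Hausdorff
dimension, Green function, distance function, uniform rectifiability.

\medskip\noindent
AMS classification (MSC2020): 28A75, 28A78, 30C85, 31A15, 35J70.

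\tableofcontents

\section{Motivation and a description of the results}

\subsection{Motivation}

David, Feneuil, and Mayboroda \cite{DFM} constructed elliptic measures for operators whose
coefficients degenerate at a rough boundary. Their basic example, on a domain $\Omega$ with
boundary $\Gamma$, is
\begin{equation}\label{defL}
L=L_\beta=-\dv\,\delta^{-\beta}\nabla,\qquad \delta(X)=\dist(X,\Gamma).
\end{equation}
In a half-space, and for $-1<\beta<1$, this is the extension operator of Caffarelli and
Silvestre \cite{CS}. Among the motivations listed in \cite{DFM} is the dimension of these
measures. The authors recall the theorems of Makarov, Jones and Wolff, and Bourgain, and
remark that they know of no counterpart for degenerate operators. A second motivation is the
link between absolute continuity and rectifiability.

We address both questions in the plane, for the operator \eqref{defL} itself, with the
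Euclidean distance. The classical planar theorems rest on the fact that $\log|\nabla u|$ is
harmonic, away from critical points, when $u$ is. This is lost for $\beta\neq0$. The equation
$Lu=0$ has a drift of size $|\beta|/\delta$, which is felt equally at all scales and is in
general discontinuous. Nevertheless, the number $1$ remains an exact threshold for the
dimension.

\subsection{Earlier work}

By $\dim\omega$ we mean the least Hausdorff dimension of a Borel set that carries $\omega$.
Makarov \cite{Ma} proved that harmonic measure in a simply connected planar domain has
dimension $1$ and vanishes on all sets of smaller dimension. After work of Carleson
\cite{Ca} on Cantor sets, Jones and Wolff \cite{JW} proved that $\dim\omega\le1$ for every
planar domain, and Wolff \cite{W1} that $\omega$ is carried by a set of $\sigma$-finite
length. In $\R^n$, $n\ge3$, the dimension can exceed $n-1$ \cite{W2} but stays away from $n$
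\cite{Bo}. The gap was recently shown to be uniform in $n$ \cite{CoS,BJ}.

For uniformly elliptic operators in the plane the dimension can be close to $2$ \cite{Sw}.
There are bounds in terms of the ellipticity \cite{GM}, and Wolff's theorem has been
extended to some operators with regular coefficients \cite{GPT,GM}. So the theorems below
cannot follow from the size of the coefficients alone. The closest analogue of our results is
for $p$-harmonic measure, whose dimension lies on one side of $1$ or the other according to
the sign of $p-2$; see \cite{BL,LNP,ALV}. There $\log|\nabla u|$ is a subsolution or a
supersolution of the linearized equation, a property that we do not have here.

For the Laplacian, absolute continuity implies rectifiability \cite{HMU,AHM}, and the
quantitative statement extends to uniformly elliptic coefficients with a Carleson condition
\cite{HMMTZ}. For degenerate operators this can fail completely, even with natural
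coefficients \cite{DEM}.

\subsection{The main results and an outline of the proofs}

From now on $\Omega\subset\R^2$ is a bounded domain, and $\omega^X$ is the elliptic measure
of $L_\beta$ with pole $X$. Its null sets do not depend on $X$. Our main theorem needs no
other assumption on $\Omega$.

\begin{theorem}\label{TJW}
Let $0<\beta\le1$. Then $\omega^X$ is carried by a set of $\sigma$-finite length. More
precisely, there is $C=C(\beta)$ such that for $X\in\Omega$ and $0<\eps<1$ we can find a
Borel set $E\subset\Gamma$ with
\[
\omega^X(E)\ge1-\eps\qquad\text{and}\qquad\cH^1(E)\le C\eps^{-C}\delta(X).
\]
\end{theorem}

Together with Wolff's theorem, the next result shows that in the range $-1<\beta<1$ the bound
$\dim\omega\le1$ holds for all domains exactly when $\beta\ge0$.

\begin{theorem}\label{TEx}
For $-1<\beta<0$ and $d<2$ there is a bounded planar domain for which $\dim\omega^X>d$.
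\end{theorem}

For negative exponents it is the lower bound of Makarov that survives.

\begin{theorem}\label{TMak}
There is an absolute constant $\beta_0>0$ such that if $-\beta_0<\beta<0$ and $\Omega$ is
simply connected, then $\omega^X$ vanishes on every Borel set of dimension less than $1$.
\end{theorem}

Both bounds are strict when $\Gamma$ is nowhere flat. Say that $\Gamma$ is
\emph{$\eps_0$-wiggly} if no line segment $S$ lies in the $(\eps_0\diam S)$-neighborhood of
$\Gamma$. The von Koch snowflake is an example.

\begin{theorem}\label{TWig}
Let $\Gamma$ be $\eps_0$-wiggly. In the setting of Theorem \ref{TJW},
$\dim\omega^X\le1-\eta$. In the setting of Theorem \ref{TMak}, $\omega^X$ vanishes on every
Borel set of dimension less than $1+\eta$. Here $\eta>0$ depends only on $\beta$ and
$\eps_0$.
\end{theorem}

Next comes the free boundary result. The corkscrew and Harnack chain conditions are the
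conditions (H1) and (H2) of \cite{DFM}. We say that $\omega\in A_\infty(\cH^1)$ if for each
$\eps>0$ there is $\eps'>0$ with the following property. Whenever $B$ is a disc centered on
$\Gamma$ with radius less than $\diam\Omega$, $X_B$ is a corkscrew point for $B$, and
$E\subset B\cap\Gamma$ is a Borel set with $\omega^{X_B}(E)\le\eps'$, we have
$\cH^1(E)\le\eps\cH^1(B\cap\Gamma)$.

\begin{theorem}\label{TUR}
Let $0<\beta<1$. Assume that $\Omega$ satisfies the corkscrew and Harnack chain conditions
and that $\Gamma$ is Ahlfors regular of dimension $1$. If $\omega\in A_\infty(\cH^1)$, then
$\Gamma$ is uniformly rectifiable.
\end{theorem}

All the positive results come from one estimate. Fix a pole $X_0$, dilate so that
$\delta(X_0)=1$, and let $G$ be the Green function with this pole. Put
\begin{equation}\label{deftheta}
\theta=\frac{G}{\delta^{1+\beta}},\qquad \alpha=\delta\,|\nabla\log\theta|,\qquad
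S_s=\{s<G<2s\},\qquad \Omega_0=\Omega\sm\overline B(X_0,1/2).
\end{equation}
The function $\theta$ plays the role of the density of $\omega^{X_0}$ with respect to length,
at the scale $\delta$.

\begin{theorem}\label{TG}
There are constants $p$, $s_0$, and $C$, which depend only on $\beta$, such that
\[
\sup_{0<s\le s_0}\int_{S_s}\theta^{p}\,\frac{dX}{\delta}
+\int_{\Omega_0}\alpha^4\,\theta^p\,\frac{dX}{\delta}\le C,
\]
with $0<p<1$ in the setting of Theorem \ref{TJW}, and $p>1$ in the setting of
Theorem \ref{TMak}.
\end{theorem}

As in \cite{Ca,JW}, the starting point is to follow the integral of $k\log k$ over the level
curves of $G$, where $k$ is the flux density. Its derivative is an average of the curvature
of these curves. (The normalized curvature and the flux measure that we use also appear in
\cite{CoS,BJ}.) When $\beta\neq0$ this average has no evident sign. In Section \ref{SFields}
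we correct it with two divergences. One is the divergence of a multiple of
$\nabla^\perp\arg\nabla G$. The other is built from the angle between $\nabla G$ and
$\nabla\delta$, in the manner of the entropies for the eikonal equation \cite{JK,DKMO}, and
is arranged so that the singularities of $\delta$ contribute with the good sign. In Section
\ref{SAlg} we choose the second field so that the corrected integrand is pointwise coercive.
Theorem \ref{TG} is proved in Section \ref{SGreen}, its consequences are drawn in Sections
\ref{SDim} and \ref{SUR}, and Section \ref{SEx} contains the example.

Some natural questions are not settled here. We do not know whether Theorem \ref{TMak} holds
for all $\beta\in(-1,0)$, whether the absolutely continuous part of $\omega$ in Theorem
\ref{TJW} is always rectifiable, or what the right statements are in higher dimensions.

\section{The elliptic measure and the Green function}\label{SPre}

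Until Section \ref{SEx} we are in one of the following two cases.
\begin{itemize}
\item[(P)] $0<\beta\le1$ and $\Omega$ is any bounded domain.
\item[(N)] $-1/16\le\beta<0$ and $\Omega$ is bounded and simply connected.
\end{itemize}
The positive constants $c$ and $C$ depend only on $\beta$, unless we say otherwise. In case
(N), those of the present section are absolute. We write $w=\delta^{-\beta}$.

A solution of $Lu=0$ satisfies $\Delta u=\beta\delta^{-1}\nabla\delta\cdot\nabla u$. Hence it
lies in $W^{2,4}_{loc}\subset C^1$, and the Harnack inequality and the interior estimates
hold uniformly on Whitney discs. Since $\Omega$ need not satisfy the assumptions of
\cite{DFM}, we first check that $\omega$ and $G$ exist.

\begin{lemma}\label{Lbar}
There are $a\in(0,1)$ and a locally Lipschitz function $D$, with $\delta/2\le D\le2\delta$,
such that $LD^a\ge c\,w\,\delta^{a-2}$ in $\Omega$.
\end{lemma}

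\begin{proof}
In case (P), take $D=\delta$ and $a=\beta/2$. The function $\log\delta$ is an infimum of
harmonic functions, hence superharmonic. So
\[
\dv(w\nabla\delta^a)=a\dv(\delta^{a-\beta}\nabla\log\delta)\le-a(\beta-a)\,w\,\delta^{a-2}.
\]
In case (N), let $D^{-1}|dX|$ be the hyperbolic metric of $\Omega$, and take $a=1/8$. Then
$\Delta\log D=-D^{-2}$, and Koebe's theorems give $\delta/2\le D\le2\delta$ and
$|\nabla D|\le2$. Therefore
\begin{equation}\label{coer}
w^{-1}\dv(w\nabla D^a)\le aD^{a-2}\,(-1+4a+4|\beta|)\le-\tfrac1{32}D^{a-2}.\qedhere
\end{equation}
\end{proof}

For $\xi\in\Gamma$ and $r>0$, the lemma shows that $C(D/r)^a+r^{-2}|X-\xi|^2$ is a
supersolution in $\Omega\cap B(\xi,r)$. Thus every boundary point is regular, the continuous
Dirichlet problem is solvable, and it defines probability measures $\omega^Y$ with
\begin{equation}\label{tail}
\omega^Y\big(\Gamma\sm B(Y,K\delta(Y))\big)\le CK^{-a}\qquad\text{for }K\ge1.
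\end{equation}

Let $G(X,Y)$ be the increasing limit of the Green functions of an exhaustion of $\Omega$. It
is symmetric, and $\int G(\cdot,Y)\,w\,\delta^{a-2}\le C\delta(Y)^a$ by Lemma \ref{Lbar}.
With Harnack's inequality and a comparison with the Green function of a disc, this gives
$G(X,Y)\approx\delta(Y)^\beta$ when $|X-Y|=\delta(Y)/4$.

We now fix $X_0$ with $\delta(X_0)=1$, write $\omega=\omega^{X_0}$ and $G=G(\cdot,X_0)$, and
use the notation \eqref{deftheta}. For $Y\in\Omega_0$,
\begin{equation}\label{basic}
G(Y)\le C\delta(Y)^a\qquad\text{and}\qquad
\omega\big(B(Y,C\delta(Y))\big)\ge c\,\theta(Y)\,\delta(Y).
\end{equation}
For the first bound, compare $G$ with $D^a$. For the second, note that by \eqref{tail} and
Harnack's inequality, $\omega^X(B(Y,C\delta(Y)))\ge c\,\delta(Y)^{-\beta}G(X,Y)$ when
$|X-Y|=\delta(Y)/4$. By the maximum principle this persists outside of that circle, and in
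particular at $X=X_0$.

We choose $s_0$ so small that $\{G\le2s_0\}\subset\Omega_0$.

\begin{lemma}\label{Lrep}
Let $u\ge0$ be a solution in $\Omega$. For $s\le s_0$, the measure
$d\omega_s=s^{-1}\mathbf 1_{S_s}w|\nabla G|^2dX$ is a probability measure, and
\begin{equation}\label{rep1}
u(X_0)=\int u\,d\omega_s,\qquad d\omega_s\le C\theta\,\frac{dX}\delta.
\end{equation}
For $r<1/4$, and with $\Sigma_r=\{r<\delta<2r\}$,
\begin{equation}\label{rep2}
u(X_0)\le C\int_{\Sigma_r}u\,\theta\,\frac{dX}\delta.
\end{equation}
\end{lemma}

\begin{proof}
If $\phi$ is Lipschitz, compactly supported in $\Omega$, and equal to $1$ near $X_0$, then
\[
u(X_0)=\int w\,(u\nabla G-G\nabla u)\cdot\nabla\phi.
\]
Take $\phi=\min(1,(G/s-1)_+)$. Then $G\nabla\phi$ is the gradient of a compactly supported
Lipschitz function, so the second term vanishes. This is the identity in \eqref{rep1}, and
$u=1$ gives the total mass. For \eqref{rep2} take $\phi=\min(1,(\delta/r-1)_+)$. The
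inequalities follow from $\delta|\nabla u|\le Cu$ and $\delta|\nabla G|\le CG$ on
$\Omega_0$.
\end{proof}

We also need some information on the critical points of $G$. In complex notation, the
equation gives $|\bar\partial(\partial G)|\le|\partial G|/\delta$ away from $X_0$. Let $B$ be
a disc with $2B\subset\Omega\sm\{X_0\}$, and let $\psi$ be the Cauchy transform of
$\mathbf 1_B\,\bar\partial\partial G/\partial G$, where the quotient is $0$ when
$\partial G=0$. We get the usual factorization
\begin{equation}\label{sim}
\partial G=e^\psi f\ \text{ in }B,\qquad f\text{ holomorphic},\quad\psi\in W^{1,4}(B),
\quad|\psi|\le C.
\end{equation}
In particular the critical points are isolated.

\begin{lemma}\label{Lgrad}
There is $r_0\in[c,1/8]$ such that $G\approx|\nabla G|\approx1$ on
$B(X_0,2r_0)\sm B(X_0,r_0)$. On $\Omega_1=\Omega\sm\overline B(X_0,r_0)$ we have
$\delta|\nabla G|\le CG$, and in case (N) also $\delta|\nabla G|\ge cG$.
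\end{lemma}

\begin{proof}
Put $g=G+\frac1{2\pi}\log|X-X_0|$. Since $w$ is Lipschitz near $X_0$ and $w(X_0)=1$, $Lg$ is
the divergence of a bounded field in $B(X_0,1/2)$, and $|Lg|\le C/|X-X_0|$. Hence $g$ is
bounded in $C^{1/2}(B(X_0,1/4))$, and the interior estimates on annuli give
$|\nabla g|\le C|X-X_0|^{-1/2}$ near $X_0$. This proves the first assertion. The upper bound
on $\Omega_1$ is the interior gradient estimate.

Assume now (N). First, $G$ has no critical point. Near such a point $Y$, the function
$G-G(Y)$ would have alternating signs in at least four sectors \cite{HW}. The set
$\{G>G(Y)\}$, which includes $X_0$, is connected by the maximum principle. So we can join two
positive sectors inside it, and get a Jordan curve through $Y$ that surrounds a negative
sector. The interior of this curve lies in $\Omega$, which contradicts the minimum principle
for the supersolution $G$.

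Next, $\mathcal L=-D^2w^{-1}L$ is the hyperbolic Laplacian plus a measurable drift of
hyperbolic length at most $1/8$, and $\mathcal L+\frac1{32}$ has a positive supersolution by
\eqref{coer}. Its Green function is $\mathfrak g(X,Y)=G(X,Y)w(Y)$. For such operators,
Ancona's inequality \cite{An} says that
$\mathfrak g(Y',X)\le C\mathfrak g(Y',Y)\mathfrak g(Y,X)$ when $Y$ lies on the geodesic from
$X$ to $Y'$, at distance at least $1$ from both ends, with an absolute constant $C$. Moreover
$\mathfrak g(Y',Y)\le Ce^{-d(Y',Y)/2}$ for such points, where $d$ is the hyperbolic distance,
because $e^{-d(\cdot,Y)/2}$ is a supersolution.

So, if $d(Y,X_0)\ge1$, we can go a bounded distance beyond $Y$ on the geodesic from $X_0$ and
find $Y'$ with $G(Y')\le G(Y)/2$. Thus $\delta|\nabla G|\ge cG$ at some point between $Y$ and
$Y'$. This lower bound propagates along Harnack chains of bounded length in
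$\Omega\sm\{X_0\}$. Indeed the function $f$ of \eqref{sim} has no zero, so
$\log\big(C\sup_B(G/\delta)/|f|\big)$ is positive and harmonic in $B$, and Harnack's
inequality applies to it.
\end{proof}

\section{Three vector fields}\label{SFields}

In this section we work in the open set $\Omega_1\cap\{\nabla G\ne0\}$. Put
\[
U=G^{1/(1+\beta)},\quad \rho=|\nabla U|,\quad \lambda=\frac U\rho,\quad q=\frac U\delta,
\quad z=\frac\lambda\delta=\frac q\rho,\quad k=q^\beta\rho.
\]
Let $\nu=\nabla U/\rho=(\cos\vartheta,\sin\vartheta)$, where $\vartheta$ is defined locally,
and let $\tau=\nu^\perp$ be its image by the rotation of angle $\pi/2$. Almost everywhere we
can write
\[
e=\nabla\delta=\cos\chi\;\nu+\sin\chi\;\tau.
\]
We shall use the abbreviations
\[
P=1-\cos\chi,\qquad t=1-\frac1z,\qquad x=z\cos\chi-1=z(t-P),\qquad F=z^{-\beta},
\]
and
\[
W=-\lambda(\nabla\vartheta)^\perp
=\lambda(\partial_\tau\vartheta)\,\nu-\lambda(\partial_\nu\vartheta)\,\tau,\qquad
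H=W\cdot\nu=\lambda\dv\nu.
\]
For a half-plane with the pole at infinity, $z=1$ and $P$, $t$, $x$, $W$ all vanish. By Lemma
\ref{Lgrad}, $z\ge z_0$ for some constant $z_0>0$. In case (N) we have $z_0\le z\le z_1$,
with absolute constants.

Since $(1+\beta)k\nu=w\nabla G$, the equation is $\dv(k\nu)=0$, that is,
$\lambda\partial_\nu\log k=-H$. The symmetry of the Hessian of $U$ gives
$\partial_\tau\log\rho=\partial_\nu\vartheta$. It follows that, almost everywhere,
\begin{equation}\label{grads}
\begin{aligned}
\lambda\nabla\log q&=\nu-ze=-x\nu-z\sin\chi\;\tau,\\
\lambda\nabla\log\rho&=\beta x\nu-W,\\
\lambda\nabla\log k&=-W-\beta z\sin\chi\;\tau,\\
\lambda\nabla\log z&=W-(1+\beta)x\nu-z\sin\chi\;\tau.
\end{aligned}
\end{equation}
For a vector field $V$ we write $\cD V=\lambda k^{-1}\dv(kV)$. An inequality $\cD V\ge f$
means that $\dv(kV)\ge kf/\lambda$ in the sense of distributions. Notice that
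$\cD(f\nu)=\lambda\partial_\nu f$.

\begin{lemma}\label{Ltwo}
We have $\cD(-\log k\;\nu)=H$ and $\cD(FW)=F\,(H+\beta^2xH-\beta|W|^2)$.
\end{lemma}

\begin{proof}
The first identity is the equation. For the second, observe that
$kFW=-U\rho^\beta(\nabla\vartheta)^\perp$ and that $(\nabla\vartheta)^\perp$ is divergence
free. Hence $\cD(FW)=FW\cdot\lambda\nabla\log(U\rho^\beta)$, and we apply \eqref{grads}.
\end{proof}

The third field involves $e$, which is not continuous.

\begin{lemma}\label{Lthird}
Let $\Phi=\Phi(z)$ and $A=A(z,P)$ be $C^1$ functions such that $\Phi\ge0$ and $A_P\ge0$. Then
$V=A\nu-\Phi e$ satisfies
\begin{equation}\label{DV}
\begin{aligned}
\cD V\ge{}&zA_z\big(H-(1+\beta)x\big)+A_P\big(\sin\chi\;W\cdot\tau-z\sin^2\chi\big)\\
&+(z\Phi'-\Phi)\big(z+\beta z\cos^2\chi-W\cdot e\big)+\beta z\Phi-(1+\beta)z\Phi'\cos\chi.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
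Suppose first that $\lambda\nabla e=z\,e^\perp\otimes e^\perp$, as is the case where the
nearest point of $\Gamma$ is locally constant. Then
$\lambda\partial_\nu P=\sin\chi\;W\cdot\tau-z\sin^2\chi$, so $\cD(A\nu)$ is the first line of
the right-hand side of \eqref{DV}. Also, by \eqref{grads},
\[
\cD(\Phi e)=\Phi\,\big(z-W\cdot e-\beta z\sin^2\chi\big)
+z\Phi'\,\big(W\cdot e-(1+\beta)x\cos\chi-z\sin^2\chi\big),
\]
which is the opposite of the second line. So there is equality in this case.

In general, take a dense sequence $(\xi_i)$ in $\Gamma$, and put
$\delta_j=\min_{i\le j}|X-\xi_i|$, $e_j=\nabla\delta_j$, and
\[
V_j=A(z,1-\nu\cdot e_j)\,\nu-\Phi(z)\,e_j.
\]
Here $z$, $\nu$, and $k$ are left unchanged. We have $\delta_j\to\delta$, and $e_j\to e$
almost everywhere. Inside the Voronoi cells of $\xi_1,\dots,\xi_j$, we have
$\nabla e_j=\delta_j^{-1}e_j^\perp\otimes e_j^\perp$. By the computation above and dominated
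convergence, the absolutely continuous part of $\dv(kV_j)$ tends in $L^1_{loc}$ to
$k/\lambda$ times the right-hand side of \eqref{DV}.

The singular part lives on the edges. Let $e'$ and $e''$ be the values of $e_j$ on the two
sides of an edge, and define $P'$, $P''$, $V'$, $V''$ accordingly. The normal that points from
the first cell to the second is a positive multiple of $e'-e''$, and
\[
(V''-V')\cdot(e'-e'')=\big(A(z,P'')-A(z,P')\big)(P''-P')+\Phi(z)|e'-e''|^2\ge0.
\]
So the singular part is nonnegative, and we let $j$ tend to $+\infty$.
\end{proof}

\section{An elementary inequality}\label{SAlg}

Put $\ell=\ell(z)=\int_1^zy^{-1-\beta}dy$, so that $\beta\ell=1-F$, and
$\Lambda=zF=z^{1-\beta}$. We apply Lemma \ref{Lthird} with
\begin{equation}\label{choice}
\Phi=z\,t_+^2,\qquad A=A_0(z)+\tfrac32\Big[\big(t+\tfrac P9\big)_+^2-t_+^2\Big],
\end{equation}
where $A_0$ is the $C^1$ function such that $A_0=0$ for $z\ge1$ and $zA_0'=-\ell+2F(1-z)$ for
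$z\le1$. Notice that $z\Phi'-\Phi=2t_+$ and $z\,dt/dz=1-t$. Lemmas \ref{Ltwo} and
\ref{Lthird} give
\begin{equation}\label{sum}
\cD\Big(-\frac1\beta\log k\;\nu-\frac1\beta FW+V\Big)\ge\cE:=F|W|^2+\bb\cdot W+zN,
\end{equation}
where
\begin{align*}
\bb&=\big(\ell+\beta\Lambda(P-t)+zA_z\big)\nu+A_P\sin\chi\;\tau-2t_+e,\\
N&=(1+\beta)zA_z(P-t)-A_P\sin^2\chi+2t_+P(1-\beta\cos\chi)
+t_+^2\big((1+\beta)\cos\chi+\beta z\big).
\end{align*}
These are explicit functions of $z$, $\chi$, and $\beta$, which also make sense for
$\beta=0$. We complete the square:
\begin{equation}\label{square}
\cE=F\Big|W+\frac{\bb}{2F}\Big|^2+z\Big(N-\frac{|\bb|^2}{4\Lambda}\Big).
\end{equation}

\begin{lemma}\label{Lalg}
For $0\le\beta\le1$ and all $\chi$,
\[
N-\frac{|\bb|^2}{4\Lambda}\ge
\begin{cases}
\frac18\Lambda\,(P+|t|)^2&\text{if }0<z\le1,\\[2pt]
\frac1{36}\big((1-\beta+\beta z)t^2+P^2\big)&\text{if }z\ge1.
\end{cases}
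\]
\end{lemma}

\begin{proof}
Recall that $0\le P\le2$ and $\sin^2\chi=P(2-P)$.

\medskip\noindent{\bf Step 1:} The case $z\le1$.
Set
\[
y=P+|t|,\qquad r=\big(\tfrac P9-|t|\big)_+,\qquad v=\frac{3(1+|t|)\,r}\Lambda.
\]
If $r>0$, then $|t|<2/9$, so $1\le(1+|t|)/\Lambda\le(1+|t|)^2<3/2$ and $3r\le v\le9r/2$; in
addition $y=9r+10|t|$. If $r=0$, then $|t|\le y\le10|t|$. In both cases
\begin{equation}\label{ybounds}
|t|+2v\le y\le10|t|+3v.
\end{equation}
Since $z^\beta\le1+\beta(z-1)$, we have $-\ell\ge F(1-z)=\Lambda|t|$. Thus
\[
zA_z=-\ell+\Lambda(2|t|+v)\ge\Lambda(3|t|+v),\qquad A_P=\frac r3\le\frac{\Lambda v}9,
\]
and, as $\sin^2\chi\le\min(1,2y)$,
\[
N\ge\Lambda y\Big((1+\beta)(3|t|+v)-\frac{2v}9\Big),\qquad
|\bb|^2\le\Lambda^2\Big((\beta y+2|t|+v)^2+\frac{v^2}{81}\Big).
\]
By \eqref{ybounds}, $y^2\le y(10|t|+3v)$, $(2|t|+v)^2\le y(4|t|+v/2)$, and $v^2\le yv/2$.
Therefore
\[
\frac4\Lambda\Big(N-\frac{|\bb|^2}{4\Lambda}\Big)
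\ge y\Big((8+8\beta-10\beta^2)|t|+\big(\tfrac52+2\beta-3\beta^2\big)v\Big)
\ge y\big(6|t|+\tfrac32v\big)\ge\frac{y^2}2.
\]

\medskip\noindent{\bf Step 2:} The case $z\ge1$, reduction to $\beta=0$ and $\beta=1$.
Now $0\le t<1$, $zA_z=P(1-t)/3$, and $A_P=t/3+P/27$. In particular $N$ is an affine function
of $\beta$. We write $\bb=\bb_0+b_1\nu$, with
\begin{align*}
\bb_0&=\Big(-(1+\beta)t+\big(\beta+\tfrac13\big)P+\tfrac53tP\Big)\nu
+\sin\chi\,\Big(\tfrac P{27}-\tfrac53t\Big)\tau,\\
b_1&=\ell-t+\beta(\Lambda-1)(P-t).
\end{align*}
If $\Lambda=1$, then $b_1=0$. Otherwise the Cauchy--Schwarz inequality gives
$|\bb|^2/\Lambda\le|\bb_0|^2+b_1^2/(\Lambda-1)$. Clearly $\ell\ge t$, and by the convexity of
$\sinh$ on $[0,+\infty)$,
\[
\ell=z^{-\beta/2}\,\frac{z^{\beta/2}-z^{-\beta/2}}\beta
\le z^{-\beta/2}\big(z^{1/2}-z^{-1/2}\big)=\sqrt\Lambda\;t.
\]
So $(\ell-t)^2\le(\Lambda-1)t^2$. We also have $\Lambda-1\le(1-\beta)zt$,
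$\beta(1-\beta)\le1/4$, and $z=1+zt$. Hence
\[
\frac{b_1^2}{4(\Lambda-1)}\le\frac{t^2}2+\frac\beta8\,zt(P-t)^2
\le\frac{t^2}2+\frac\beta8\big(tP^2+t^2+4zt^2\big).
\]
It is therefore enough to bound from below
\[
M(\beta)=N-\frac{|\bb_0|^2}4-\frac{t^2}2-\frac\beta8\big(tP^2+t^2+4zt^2\big).
\]
This is a concave function of $\beta$, and the desired lower bound is affine. So we only need
to consider the two endpoints.

\medskip\noindent{\bf Step 3:} The endpoints.
We use the bound $(\bb_0\cdot\tau)^2\le\frac{25}9t^2P(2-P)+\frac1{729}P^2$. For $\beta=0$,
\begin{align*}
N&=t^2-\tfrac23t^2P+tP+\tfrac7{27}P^2+\tfrac1{27}P^3,\\
|\bb_0|^2&\le t^2+\tfrac{20}9t^2P-\tfrac23tP+\tfrac{10}9tP^2
+\big(\tfrac19+\tfrac1{729}\big)P^2,
\end{align*}
so that
\[
M(0)\ge\tfrac14t^2-\tfrac{11}9t^2P+\tfrac76tP-\tfrac5{18}tP^2+0.23\,P^2+\tfrac1{27}P^3.
\]
Now $\frac{11}9t^2P\le\frac{10}9tP+\frac29t^2$, and
$\frac1{18}tP+\frac1{27}tP^3\ge0.09\,tP^2$. Since $\frac5{18}-0.09<0.19$, we get
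$M(0)\ge\frac1{36}t^2+0.04\,P^2$, as needed. For $\beta=1$,
\begin{align*}
N&=(2+z)t^2-\tfrac43t^2P-\tfrac43tP+\tfrac53tP^2+\tfrac{16}{27}P^2+\tfrac1{27}P^3,\\
|\bb_0|^2&\le4t^2-\tfrac{10}9t^2P-\tfrac{16}3tP+\tfrac{40}9tP^2
+\big(\tfrac{16}9+\tfrac1{729}\big)P^2,
\end{align*}
so that
\[
M(1)\ge\big(\tfrac38+\tfrac z2\big)t^2-\tfrac{19}{18}t^2P+\tfrac{31}{72}tP^2+\tfrac17P^2.
\]
Finally $\frac{19}{18}t^2P\le\frac{31}{72}tP^2+0.65\,t^3$, and so
$M(1)\ge\frac15zt^2+\frac17P^2$.
\end{proof}

Set
\[
\cG=F|W|^2+(z-1)^2+P^2.
\]

\begin{corollary}\label{Ccoer}
There is an absolute constant $\beta_0\in(0,1/16)$ such that $\cE\ge c\,\cG$ in case (P), and
also in case (N) when $\beta>-\beta_0$.
\end{corollary}

\begin{proof}
In case (P), since $z\ge z_0$, Lemma \ref{Lalg} shows that the last term of \eqref{square} is
at least $c((z-1)^2+P^2)$. Also $|\bb|\le C\Lambda(|t|+P)$, so that
\[
F^{-1}|\bb|^2\le Cz^2(|t|+P)^2\le C\big((z-1)^2+P^2\big).
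\]
The result follows from \eqref{square}.

When $z_0\le z\le z_1$, the same argument gives $\cE\ge c\,\cG$ for the value $\beta=0$. On
this range, replacing $0$ with $\beta\in[-1/16,0)$ changes $F$ by $O(|\beta|)$, $\bb$ by
$O(|\beta|(|t|+P))$, and $N$ by $O(|\beta|(t^2+P^2))$. So $\cE$ changes by $O(|\beta|\cG)$,
with absolute constants.
\end{proof}

From now on we assume that $\beta>-\beta_0$ in case (N).

\section{The estimate for the Green function}\label{SGreen}

\begin{proof}[Proof of Theorem \ref{TG}]
{\bf Step 1:} From the logarithm to a small power.
Put $m=\max(\rho,q/2)$ and $\by=\lambda\nabla\log m$. Then
\[
\log k=(1+\beta)\log m+h(z),\qquad h(z)=\beta\log z-(1+\beta)\log_+(z/2).
\]
By \eqref{sum}, the field $Z=V-\beta^{-1}(h(z)\nu+FW)$ satisfies
\[
\cD Z\ge\cE+\frac{1+\beta}\beta\,\by\cdot\nu.
\]
We claim that
\begin{equation}\label{small}
|Z|+|\by|\le C\sqrt\cG.
\end{equation}
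Indeed $F\le C$, and $|h|+\Phi+|A|\le C(|z-1|+P)$ because $z\ge z_0$. By \eqref{grads},
$\by=\beta x\nu-W$ where $z\le2$, and $\by=\nu-ze$ where $z>2$. The claim follows.

Let $\eps>0$ be small, depending only on $\beta$. Until it is fixed in Step 2, the constants
$c$ and $C$ do not depend on it. Define
\[
K=\frac{1+\beta}{\eps\beta^2},\qquad\bV=m^{-\eps\beta}k\,(K\nu+Z),\qquad
d\mu=m^{-\eps\beta}\,\frac k\lambda\,dX.
\]
By the product rule, Corollary \ref{Ccoer}, and \eqref{small},
\begin{equation}\label{divV}
\dv\bV\ge(\cE-\eps\beta\,\by\cdot Z)\,d\mu\ge c_1\,\cG\,d\mu
\end{equation}
away from the critical points, with $c_1=c_1(\beta)>0$.

Critical points only occur in case (P). Near such a point $Y$ we have $m=q/2$ and
$kz=q^{1+\beta}$, so $|\bV|$ is bounded by a multiple of $1+\rho^\beta|\nabla\vartheta|$. By
\eqref{sim}, $\rho=O(|X-Y|)$ and $|\nabla\vartheta|\le|\nabla\psi|+O(|X-Y|^{-1})$. Since
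$\beta>0$, $\bV$ is square integrable near $Y$. A cut-off at distance $r$ from $Y$ creates an
error at most $C\|\bV\|_{L^2(B(Y,2r))}$, which tends to $0$. Thus \eqref{divV} holds in all of
$\Omega_1$. In particular $\cG\,d\mu$ is locally finite there.

\medskip\noindent{\bf Step 2:} A differential inequality.
Let $\varphi$ be a smooth cut-off function that vanishes near $\overline B(X_0,r_0)$ and
equals $1$ outside of $B(X_0,2r_0)$. For $\sigma$ so large that $G\le2s_0$ on
$\{U=e^{-\sigma}\}$, set
\[
I(\sigma)=\int_{U=e^{-\sigma}}m^{-\eps\beta}k\,d\cH^1,\qquad
T(\sigma)=\int_{U=e^{-\sigma}}\bV\cdot\nu\,d\cH^1,\qquad
J(\sigma)=\int_{U>e^{-\sigma}}\varphi\,\cG\,d\mu.
\]
The statements below are for almost every $\sigma$. We test \eqref{divV} against $\varphi$
times a function of $U$, and use the coarea formula. We find that $T+c_1J$ is nonincreasing,
and that
\begin{equation}\label{mono}
T+c_1J\le\int|\bV|\,|\nabla\varphi|\le C_\eps,
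\end{equation}
where the last bound comes from Lemma \ref{Lgrad} and the interior $W^{2,2}$ estimate. Since
$|\nabla\log U|=1/\lambda$, the function $J$ is locally absolutely continuous, and $J'$ is the
integral of $m^{-\eps\beta}k\,\cG$ on the level set. By \eqref{small},
\begin{equation}\label{flux}
|T-KI|\le C\sqrt{IJ'},\qquad\text{and hence}\qquad T\ge\frac K2\,I-C\eps J'.
\end{equation}

We also have the crude bound $I(\sigma)\le C_\Omega\,e^{C\eps\sigma}$, where $C_\Omega$ may
depend on $\Omega$. Indeed the integral of $k$ on a level set is $1/(1+\beta)$. In case (P),
$m\ge U/(2\diam\Omega)$. In case (N), $m\le CU/\delta\le CU^{-C}$ by \eqref{basic}.

Let us show that $J_1=c_1J-C_\eps$ is never positive. Otherwise $J_1>0$ for $\sigma$ large.
Then $J_1\le-T\le C\eps J_1'$ by \eqref{mono} and \eqref{flux}, so $J_1$ grows at least like
$e^{\sigma/(C\eps)}$. If $\eps$ is small enough, this forces $I\le J_1^{1/2}$ for $\sigma$
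large. But we also have $J_1\le-T\le C\sqrt{IJ_1'}$, and so $J_1'\ge cJ_1^{3/2}$. Thus $J_1$
blows up in finite time, which is impossible because $J$ is finite.

We now fix $\eps$. We have proved that $J\le C$, and \eqref{mono} and \eqref{flux} give
$I\le C+CJ'$. Consequently
\begin{equation}\label{main}
\int_{\Omega_0}\cG\,d\mu+\sup_{s\le s_0}\mu(S_s)\le C.
\end{equation}
We record one more consequence. Since $J'$ is integrable, \eqref{flux} shows that
$\limsup_{\sigma\to+\infty}T\ge0$. The monotonicity of $T+c_1J$ then yields
$c_1(J(+\infty)-J)\le T\le C(I+J')$. We average in $\sigma$ and get
\begin{equation}\label{hole}
\int_{G<s}\cG\,d\mu\le C\int_{S_s}(1+\cG)\,d\mu\qquad\text{for }s\le s_0.
\end{equation}

\medskip\noindent{\bf Step 3:} Conclusion.
Set $p=1-\eps\beta/(1+\beta)$. We have $\theta=q^{1+\beta}$ and
$k/\lambda=\theta/(z^2\delta)$. Also $m\approx q$, because $z\ge z_0$. Thus
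\begin{equation}\label{conv}
z^2\,d\mu\approx\theta^p\,\frac{dX}\delta.
\end{equation}
By \eqref{grads}, $\alpha^2=(1+\beta)^2|z^{-1}\nu-e|^2=(1+\beta)^2(t^2+2P/z)$. Hence
\begin{equation}\label{conv2}
z^2\alpha^4\le C\cG\qquad\text{and}\qquad z^2\le2(1+\cG),
\end{equation}
and the theorem follows from \eqref{main}.
\end{proof}

The size of $\alpha$ detects flatness; compare with \cite{FLM}, where a similar quantity is
studied for uniformly elliptic operators. We shall use the following compactness argument
twice.

\begin{lemma}\label{Lflat}
Let $\Gamma_j$ be closed sets that converge locally to a nonempty closed set $\Gamma_\infty$,
and let $\delta_j$ and $\delta_\infty$ be the corresponding distance functions. Let $O$ be a
connected open set disjoint from $\Gamma_\infty$. Assume that on each open set
$O'\Subset O$, and for $j$ large, $u_j$ is a positive solution of
$\dv(\delta_j^{-\beta}\nabla u_j)=0$, and that
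$\nabla\log(u_j/\delta_j^{1+\beta})\to0$ in $L^4(O')$. Then $\delta_\infty$ is affine on $O$.
\end{lemma}

\begin{proof}
By the interior estimates, suitable multiples of the $u_j$ converge in $C^1_{loc}(O)$ to
$\delta_\infty^{1+\beta}$. The limit equation says that $\Delta\delta_\infty=0$. A harmonic
function whose gradient has constant length is affine.
\end{proof}

\begin{lemma}\label{Ldecay}
If $\Gamma$ is $\eps_0$-wiggly, then $\int_{S_s}\theta^p\,\delta^{-1}dX\le Cs^\gamma$ for
$s\le s_0$. Here $\gamma\in(0,1)$ and $C$ depend only on $\beta$ and $\eps_0$.
\end{lemma}

\begin{proof}
For $Y\in\Omega_0$, the average of $\alpha^4$ on $B(Y,\delta(Y)/8)$ is at least
$c(\beta,\eps_0)$. Otherwise we rescale a sequence of counterexamples so that $Y=0$ and
$\delta(Y)=1$, and apply Lemma \ref{Lflat}. Then $\delta_\infty$ is affine on $B(0,1/8)$, and
the points $X-\delta_\infty(X)\nabla\delta_\infty(X)$ fill a segment in $\Gamma_\infty$. This
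contradicts the wiggliness.

Set $Q(s)=\int_{G<s}(1+\cG)\,d\mu$, and cover $\{G<s\}$ by such discs, with bounded overlap.
We use Harnack's inequality, the bound $z\ge z_0$, \eqref{conv}, and \eqref{conv2}, and then
\eqref{hole}. For $s$ small and some $C_1\ge1$, we get
\[
Q(s)\le C\int_{G<C_1s}\cG\,d\mu\le C\int_{S_{C_1s}}(1+\cG)\,d\mu.
\]
So $Q(s)\le C$ by \eqref{main}, and $Q(s)\le C(Q(2C_1s)-Q(s))$. Thus $Q(s)\le Cs^\gamma$, and
we conclude with \eqref{conv} and \eqref{conv2}.
\end{proof}

\section{The dimension of the elliptic measure}\label{SDim}

\begin{proof}[Proof of Theorem \ref{TJW}]
By scale invariance we may assume that $X=X_0$ and $\delta(X_0)=1$. Let $\kappa>0$ be small.
Put $S_s'=S_s\cap\{\theta\ge\kappa\}$ and
\[
E_s=\Gamma\cap\bigcup_{Y\in S'_s}B\big(Y,\delta(Y)/\kappa\big).
\]
Since $p<1$, \eqref{rep1} and Theorem \ref{TG} give $\omega_s(S_s\sm S_s')\le C\kappa^{1-p}$.
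We apply \eqref{rep1} to $u(Y)=\omega^Y(\Gamma\sm E_s)$, use \eqref{tail} on $S'_s$, and obtain
\begin{equation}\label{most}
\omega(\Gamma\sm E_s)\le C\kappa^{1-p}+C\kappa^a.
\end{equation}
Let $\xi\in E_s$, let $Y\in S'_s$ be a corresponding point, and set $r=2\delta(Y)/\kappa$. By
\eqref{basic},
\begin{equation}\label{dens}
\omega(B(\xi,r))\ge c\,\theta(Y)\delta(Y)\ge c\kappa^2r.
\end{equation}
Moreover $\delta(Y)^{1+\beta}\le2s/\kappa$, so $r$ tends to $0$ with $s$.

Let $E$ be the set of points that lie in $E_{2^{-j}}$ for infinitely many $j$. By Fatou's
lemma, $E$ also satisfies \eqref{most}. Each of its points is the center of arbitrarily small
discs for which \eqref{dens} holds, so $\cH^1(E)\le C\kappa^{-2}$ by the Vitali covering
lemma. This is the quantitative statement, and we get the first one by taking a sequence of
values of $\kappa$ that tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TWig} for $\beta>0$]
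We repeat the argument with $S'_s=S_s\cap\{\theta\ge s^{-\gamma/2}\}$. By Lemma \ref{Ldecay},
$\omega_s(S_s\sm S_s')\le Cs^{\gamma/2}$. On $S'_s$ we have
$\delta^{1+\beta}\ge s/\theta\ge\theta^{-1-2/\gamma}$, that is, $\theta\ge\delta^{-\eta}$ with
$\eta=(1+\beta)/(1+2/\gamma)$. So \eqref{dens} becomes
$\omega(B(\xi,r))\ge c(\kappa r)^{1-\eta}$. Hence $\cH^{1-\eta}(E)<+\infty$, while
$\omega(\Gamma\sm E)\le C\kappa^a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TMak}, and of Theorem \ref{TWig} for $\beta<0$]
Now $p>1$. Set $\gamma=0$ for Theorem \ref{TMak}, and let $\gamma$ be as in Lemma
\ref{Ldecay} for Theorem \ref{TWig}. In this proof $C$ may also depend on $\Omega$. Fix
\[
0<d<1+\min\Big(1,\frac{a\gamma}{p-1}\Big)\qquad\text{and}\qquad 0<\kappa<d/2.
\]
It is enough to show that $\omega(E)=0$ when $\cH^{d-2\kappa}(E)=0$.

Let $r$ be small. On $\Sigma_r\cap\{\theta\ge r\}$ we have $r^2\le G\le Cr^a$, so this set is
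covered by $C\log(1/r)$ layers $S_s$ with $s\le Cr^a$. By the lower bound in Lemma
\ref{Lgrad}, $\theta\,\delta^{-1}dX\le C\,d\omega_s$ on each layer. With Theorem \ref{TG} or
Lemma \ref{Ldecay}, this yields
\begin{equation}\label{layers}
\int_{\Sigma_r}\theta\,\frac{dX}\delta\le C\log\frac1r,\qquad
\int_{\Sigma_r\cap\{\theta>r^{d-1}\}}\theta\,\frac{dX}\delta
\le Cr^{a\gamma-(p-1)(d-1)}\log\frac1r.
\end{equation}
The last exponent is positive.

Let $E_r$ be a union of $n_r$ discs of radius $r$, and apply \eqref{rep2} to
$u(Y)=\omega^Y(E_r)$. We cut $\Sigma_r$ into three parts. Where $\theta>r^{d-1}$, we use the
second bound in \eqref{layers}. Where $\dist(Y,E_r)\ge r^{1-\kappa}$, we have
$u\le Cr^{a\kappa}$ by \eqref{tail}, and we use the first bound. The remaining part has area
at most $Cn_rr^{2-2\kappa}$, and $\theta/\delta\le r^{d-2}$ there. Altogether
\[
\omega(E_r)\le Cn_r\,r^{d-2\kappa}+Cr^{\kappa'}
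\]
for some $\kappa'>0$. If $\cH^{d-2\kappa}(E)=0$, we can cover $E$ by such sets $E_r$, with
$r=2^{-j}$ and $j\ge j_0$, in such a way that $j_0$ is as large, and
$\sum_rn_rr^{d-2\kappa}$ as small, as we wish. We sum over $r$ and get $\omega(E)=0$.
\end{proof}

\section{Uniform rectifiability}\label{SUR}

\begin{proof}[Proof of Theorem \ref{TUR}]
The assumptions (H1)--(H6) of \cite{DFM} hold for $\Omega$, $w\,dX$, and $\cH^1_{|\Gamma}$;
see Sections 3.2 and 13 there. By the maximum principle, the elliptic measure and the Green
function of \cite{DFM} are the ones above. We need their comparison
\cite[Section 15]{DFM}: if $Y$ is a corkscrew point for $B(\xi,r)$ and $X_0\notin B(\xi,2r)$,
then $\omega(B(\xi,r))\approx r^{-\beta}G(Y)\approx r\,\theta(Y)$. In this proof the
constants also depend on the geometric and $A_\infty$ constants.

Given $\eps>0$, call $(\xi,r)$ \emph{bad} if there is no line $\mathbb L$ such that, in
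$B(\xi,r)$, each of $\Gamma$ and $\mathbb L$ lies within $\eps r$ of the other. By
\cite[Theorem I.2.4]{DS}, $\Gamma$ is uniformly rectifiable if for each $\eps$ the measure
$\mathbf 1_{bad}\,d\cH^1(\xi)\,dr/r$ is a Carleson measure. By the
John--Nirenberg--Str\"omberg lemma \cite[Lemma IV.1.12]{DS}, it suffices to prove that for
each disc $B$ centered on $\Gamma$, of radius $R<\frac12\diam\Omega$,
\begin{equation}\label{JNS}
\int_0^R\mathbf 1_{bad}(\xi,r)\,\frac{dr}r\le C(\eps)
\end{equation}
on a subset of $B\cap\Gamma$ of measure at least $\frac14\cH^1(B\cap\Gamma)$.

Take for $X_0$ a corkscrew point for $2B$, and normalize $\delta(X_0)=1$, so that
$R\approx1$. For $n$ large, put
\[
\mathcal W(\xi,r)=\{Y\in\Omega\cap B(\xi,nr):\ \delta(Y)\ge r/n\}.
\]
We claim that there is $n=n(\eps)$ such that if $(\xi,r)$ is bad and $r\le1/(4n)$, then
$r^{-2}\int_{\mathcal W(\xi,r)}\alpha^4\ge1/n$. If not, we rescale a sequence of
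counterexamples so that $\xi=0$ and $r=1$. By the corkscrew and Harnack chain conditions, a
subsequence of the domains converges to a connected open set whose boundary is the limit of
the boundaries. By Lemma \ref{Lflat} its distance function is affine, so it is a half-plane.
This contradicts the badness.

Let $E$ be the set of points $\xi\in B\cap\Gamma$ such that $\omega(B(\xi,5r))<\kappa r$ for
some $r<R/5$. The Vitali covering lemma and the Ahlfors regularity give
$\omega(E)\le C\kappa$. By the $A_\infty$ property we can fix $\kappa$ so that
$\cH^1(E)\le\frac12\cH^1(B\cap\Gamma)$. For $\xi\in B\cap\Gamma\sm E$ and $r\le c(n)$, the
comparison above and Harnack's inequality show that $\theta\ge c(n)$ on $\mathcal W(\xi,r)$.
By Fubini's theorem and Theorem \ref{TG},
\[
\int_{B\cap\Gamma\sm E}\int_0^{c(n)}\mathbf 1_{bad}(\xi,r)\,\frac{dr}r\,d\cH^1(\xi)
\le C(n)\int_{\Omega_0}\alpha^4\theta^p\,\frac{dX}\delta\le C(n).
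\]
Chebyshev's inequality gives \eqref{JNS}.
\end{proof}

\section{An example for negative exponents}\label{SEx}

When $\beta<0$ the weight is small near $\Gamma$, so a fine cloud of isolated boundary points
acts as an insulator. We use such clouds to share the flux almost equally between the pieces
of a Cantor set. The idea of equalizing elliptic measure on a Cantor set through the
conductivity comes from \cite{DM}; here we are only allowed to choose the domain.

\begin{proof}[Proof of Theorem \ref{TEx}]
Let $\varrho\in(1/4,1/2)$, and let $K\subset[0,1]^2$ be the four corner Cantor set with ratio
$\varrho$. For a square $Q$ of the construction, with side $l(Q)$, denote by $Q_{[i]}$ the
closed concentric square with side $(1+2i\kappa)\,l(Q)$. We fix $\kappa<1/10$ so small that,
when $Q'$ runs over the four children of $Q$, the squares $Q'_{[8]}$ are disjoint. They lie in
the interior of $Q_{[4]}$.

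Let $0<\eps<\kappa/2$. In each ring $Q_{[5]}\sm Q_{[4]}$ we place a finite
$\eps l(Q)$-dense set, with the same pattern for all $Q$. Let $\mathcal Z$ be the union of
these sets, and put
\[
\Omega'=B(0,10)\sm K,\qquad\Omega=\Omega'\sm\mathcal Z.
\]
As always, $\delta$ is the distance to $\partial\Omega$, and $w=\delta^{|\beta|}$.

The points of $\mathcal Z$ are isolated in $\partial\Omega$, and they have zero capacity
because $w$ is bounded. So they are removable for bounded solutions, and the elliptic measure
of $\Omega$ is that of the same operator on $\Omega'$. The theory of \cite{DFM} applies to
$\Omega'$, with the measure $w\,dX$ and with the sum of arclength and of the natural measure
on $K$. Indeed, $\Omega'$ satisfies (H1) and (H2), and (H3) is clear. Each Whitney disc of
$\Omega'$ contains a bounded number of points $\zeta\in\mathcal Z$, near which $w$ is the
$A_2$ weight $|X-\zeta|^{|\beta|}$. Away from them,
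$w\approx\dist(\cdot,\partial\Omega')^{|\beta|}$. This gives (H4), and (H6) by \cite{FKS}.
Discs of radius $r\le1$ centered on $\partial\Omega'$ have weighted area comparable to
$r^{2+|\beta|}$, and (H5) holds because $|\beta|<1<\dim K$. The constants depend on $\eps$,
but we only need qualitative consequences. For a pole outside of $B(0,5)$, these are that
$\omega(K)>0$, that $G$ vanishes continuously on $K$, and that
\begin{equation}\label{riesz}
\omega(K\cap Q)=-\int w\,\nabla G\cdot\nabla\varphi
\end{equation}
when $\varphi$ is smooth, supported in the interior of $Q_{[6]}$, and equal to $1$ near
$K\cap Q$ \cite[Sections 14 and 15]{DFM}.

Fix $Q$. Let $\Pi$ be the interior of $Q_{[4]}$, minus the four squares $Q'_{[5]}$; this is a
connected open subset of $\Omega$. Take a cut-off function $\phi$ that equals $1$ on $\Pi$ and
vanishes outside of $Q_{[5]}$ and on each $Q'_{[4]}$. Its gradient is supported in the rings,
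where $w\le(\eps l(Q))^{|\beta|}$. We test the equation against $\phi^2/G$ and get
\[
\int_\Pi w\,|\nabla\log G|^2\le4\int w\,|\nabla\phi|^2\le C(\eps l(Q))^{|\beta|},
\]
with $C$ independent of $\eps$ and $Q$. On a fixed connected neighborhood of the four curves
$\partial Q'_{[6]}$, relatively compact in $\Pi$, we have $w\approx l(Q)^{|\beta|}$ and
$|\nabla\log G|\le C/l(Q)$, also uniformly in $\eps$. So, given $\eta>0$, we can choose $\eps$
so small that for every $Q$ the oscillation of $\log G$ on the union of these curves is at most
$\eta$.

Let $Q'$ and $Q''=Q'+v$ be two children of $Q$. On $Q'_{[6]}$, $\delta$ is the distance to
$\partial\Omega\cap Q'_{[5]}$, because the rest of $\partial\Omega$ lies outside of $Q'_{[8]}$.
Hence $w(X+v)=w(X)$ there, and $u=e^\eta G(\cdot+v)-G$ is a solution in $Q'_{[6]}\sm K$. It
vanishes on $K$, and it is nonnegative by the maximum principle. Let $\varphi\ge0$ be as in
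\eqref{riesz}, for $Q'$. We test the equation for $u$ against $\varphi\min(1,(u/s-1)_+)$, and
let $s$ tend to $0$. This gives $-\int w\nabla u\cdot\nabla\varphi\ge0$, that is,
\[
\omega(K\cap Q')\le e^\eta\,\omega(K\cap Q'').
\]
Therefore $\omega(K\cap Q)\le(e^\eta/4)^j$ for the squares of generation $j$. Since
$\omega(K)>0$, the mass distribution principle yields
\[
\dim\omega\ge\frac{\log4-\eta}{\log(1/\varrho)}.
\]
This exceeds $d$ when $\varrho$ is close to $1/2$ and $\eta$ is small.
\end{proof}

\end{document}
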